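\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\MString}{\mathrm{MString}}
\newcommand{\half}{[\tfrac12]}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
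\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\rk}{rk}

\title[Units of group rings and maps between Thom spectra]{Units of group rings and $\mathbb{E}_\infty$-maps between Thom spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, after $p$-completion and an unramified extension of the sphere, the $\Einf$-maps between two Thom spectra are exactly the maps between the spectra which parametrize them. This holds whenever the source is parametrized by an fp-spectrum and the target by an $\MU$-orientable map. It covers spherical group rings, $\mathrm{MSU}$, $\mathrm{MSp}$ and $\MU\langle 2n\rangle$ at all primes, and $\MSpin$ and $\MString$ at odd primes. Away from $2$, we deduce that the $\Einf$-endomorphisms of $\MString$ are classified by simultaneous Kummer congruences, and that they account for the characteristic series of all $\Einf$-String orientations of $\tmf$.

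The proofs rest on a computation of the determinant of Rezk's logarithm at large height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical bordism theories are represented by Thom spectra of infinite loop maps, and are therefore $\Einf$-rings. If $g\colon Y\to bsl_1\Sph$ is such a map, an $\Einf$-map from its Thom spectrum $Mg$ to a ring $A$ is the same as a null-homotopy of the composite $Y\to bsl_1A$ \cite{MQR,ABGHR}. Ando, Hopkins and Rezk \cite{AHR} used this to describe the $\Einf$-String orientations of $\KO$ and $\tmf$ by $p$-adic interpolation conditions. Naumann and Sprang \cite{NS} solved these conditions and found uncountably many orientations. For $\tmf$ the characteristic series are the sequences $(\lambda_mG_m)$, where $G_m$ is the Eisenstein series and, for every prime $p$, the integers $\lambda_m$ are the moments of a $p$-adic measure of total mass one.

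The factors $\lambda_m$ have nothing to do with modular forms, which suggests that they originate in $\MString$ itself. This leads to the universal form of the orientation problem: what are the $\Einf$-maps from one Thom spectrum to another? A map $X\to Y$ over $bsl_1\Sph$ induces one, and the question is whether there are others. With less commutativity there are many: every homotopy ring map $\MU\to\MU$ is $\mathbb{E}_2$ \cite{CM}. The classification results for $\Einf$-orientations in \cite{AHR,HL,Senger,BSY} concern targets of finite chromatic height, and so do not apply.

Our main result answers the question for a large class of Thom spectra. Fix a prime $p$, let $W$ be the ring of Witt vectors of the $\ZZ_p$-extension of $\FF_p$, let $\Sph_W$ be its spherical lift, and put $B=bsl_1\Sph_W$. In Theorem~\ref{thm:main} we show that the $p$-complete Thom spectrum functor induces an equivalence
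\[
 \Map_{/B}(X,Y)\xrightarrow{\ \simeq\ }\Map_{\CAlg(\Sph_W)}(Mf,Mg)
\]
for maps $f\colon X\to B$ and $g\colon Y\to B$ of connected spectra, under two hypotheses. First, $X$ is an fp-spectrum, for example a connective cover of $\KO$, $\KU$ or $\tmf$, or a spectrum with finite total homotopy. Second, $Y$ is $p$-complete of finite type and $g$ is $\MU$-orientable. The maps defined over $\Sph^\wedge_p$ are recovered as the homotopy fixed points of Frobenius, as in Mandell's theorem on cochain algebras \cite{Mandell}.

The theorem already has content when $f$ and $g$ are trivial. It then says that augmented $\Einf$-maps between the group rings $\Sph_W[X]$ and $\Sph_W[Y]$ are maps of spectra $X\to Y$ (Corollary~\ref{cor:grouprings}). The closest earlier result is the theorem of Carmeli, Nikolaus and Yuan \cite{CNY} on maps $\Sph[A]\to\Sph[A']$ for finitely generated discrete abelian groups. Related computations of maps from $\ZZ$ into a spectrum of units are in \cite{Carmeli,BSY,LL}.

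As an application we determine the monoids $\pi_0\End_{\Einf}(\MSpin\half)$ and $\pi_0\End_{\Einf}(\MString\half)$ in Theorem~\ref{thm:string}. They consist of the sequences $(\lambda_m)$ which satisfy the congruences of \cite{NS} at all odd primes. Thus, after inverting $2$, every $\Einf$-String orientation of $\tmf$ has the characteristic series of the Witten genus composed with a unique endomorphism of $\MString$ (Corollary~\ref{cor:tmf}). At $p=2$ the Spin and String twists are not $\MU$-orientable, and we obtain no result with these two spectra as targets.

The proof reduces, by descent, to a statement about the units of group rings over $\MU$. Its classical model is the integral logarithm of Oliver and Taylor on the $p$-adic group ring of an abelian $p$-group, whose kernel and cokernel are essentially the group itself \cite{Oliver}. That logarithm uses a Frobenius lift, which is not available for $\MU$. We use instead Rezk's $K(N)$-local logarithm \cite{Rezk}, with $N$ much larger than the degree under consideration.

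The paper is organized as follows. Sections~\ref{sec:null} and~\ref{sec:det} contain preliminaries. In Section~\ref{sec:log} we compute the determinant of the logarithm. In Section~\ref{sec:exp} we invert the logarithm on the completed group ring of $\ZZ$, which gives analogues of the Artin--Hasse exponential. The Yoneda lemma and Goodwillie calculus carry these to all Eilenberg--Mac\,Lane spectra, and Section~\ref{sec:general} treats arbitrary group rings. The main theorem is proved in Section~\ref{sec:thom}. Section~\ref{sec:unitsMU} describes the units of $\MU$ itself at odd primes, and Section~\ref{sec:string} contains the applications to $\MSpin$ and $\MString$.

\section{The units of group rings over complex bordism}

Fix a prime $p$. Let $\FF=\bigcup_n\FF_{p^{p^n}}$ and $W=W(\FF)$, and let $F$ be the Frobenius. The map $F-1$ is surjective on $W$, with kernel $\ZZ_p$. Let $\Sph_W$ be the ring of spherical Witt vectors \cite[Example~5.2.7]{LurieEll}, on which $F$ acts. We put
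\[
 R=\MU\otimes\Sph_W,\qquad R_*=\MU_*\otimes W .
\]
We write $\map$ for mapping spectra and $\Map$ for mapping spaces. A spectrum is \emph{connected} if its homotopy vanishes in degrees $\le0$. A $p$-complete spectrum is of \emph{finite type} if it is bounded below and its homotopy groups are finitely generated over $\ZZ_p$.

For a connective spectrum $Y$ and an $\Einf$-ring $A$ let
\[
 I(Y)=\Sigma^\infty\Omega^\infty Y,\qquad A[Y]=A\otimes\Sigma^\infty_+\Omega^\infty Y .
\]
For $A$ connective and $Y$ connected, let $U_A(Y)$ be the fiber of the map $gl_1A[Y]\to gl_1A$ induced by the augmentation. There is a canonical map $Y\to U_A(Y)$, and $Q_A(Y)$ denotes the $p$-completion of its cofiber. The goal of this part is to show that $Q_R(Y)$ receives no maps from fp-spectra.

\subsection{$H$-null spectra}\label{sec:null}

\begin{defin}
A spectrum $Z$ is \emph{$H$-null} if it is bounded below and $p$-complete, and $\map(H\FF_p,Z)=0$. Following Mahowald and Rezk \cite{MR}, a bounded below spectrum $X$ is an \emph{fp-spectrum} if $\pi_*(V\otimes X)$ is a finite group for some nonzero finite $p$-local spectrum $V$.
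\end{defin}

A limit of $H$-null spectra is $H$-null provided that it is bounded below. The proof of part (b) of the next lemma follows Margolis's argument that there are no maps from $H\FF_p$ to a finite spectrum \cite{Margolis}.

\begin{lem}\label{lem:null}
\begin{enumerate}
\item If $X$ is an fp-spectrum and $Z$ is $H$-null, then $\map(X,Z)=0$.
\item Let $Z$ be connective and $p$-complete. Suppose that $\MU\otimes Z\simeq(P\otimes\Sigma^\infty T)^\wedge_p$ as $\MU$-modules, where $P$ is a sum of non-negative shifts of $\MU$ and $T$ is a pointed space whose mod $p$ homology is finite in each degree. Then $Z$ is $H$-null.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The finite $p$-local spectra $V$ with $\map(V\otimes X,Z)=0$ form a nonzero thick subcategory. By \cite{HS} it contains all spectra of type $\ge n+1$ for some $n\ge0$. Let $V$ be of type $n$, with a $v_n$-self map $v$ (take $v=p$ if $n=0$). Then $v$ acts invertibly on $\map(V\otimes X,Z)$, so this spectrum equals $\map(v^{-1}V\otimes X,Z)$. The latter vanishes because $v^{-1}V$ is $H\FF_p$-acyclic and $Z$ is $H\FF_p$-local. Descending induction on $n$ gives the claim.

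(b) Put $T'=(\MU\otimes\Sigma^\infty T)^\wedge_p$. The Steenrod algebra $\mathcal A$ is injective among bounded below graded $\mathcal A$-modules \cite{AM,Margolis}. Hence the $E_2$-term of the Adams spectral sequence for $\map(H\FF_p,T')$ is $\Hom_{\mathcal A}(H^*T',\mathcal A)$. A class of degree $d$ in $H^*T'=H^*\MU\otimes\widetilde H^*T$ is killed by every product of $d+1$ distinct Milnor primitives: these act trivially on $H^*\MU$, and such a product has excess $d+1$. No nonzero element of $\mathcal A$ is killed by all these products, since $\mathcal A$ is free over the exterior algebra on the Milnor primitives. So $T'$ is $H$-null.

As $T'$ is of finite type, the $p$-completion of a bounded below sum of shifts of $T'$ is a retract of the corresponding product. It is therefore $H$-null too. All layers of the $\MU$-Adams tower of $Z$ have this form, and the tower converges to $Z$.
\end{proof}

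\subsection{Determinants of Frobenius lattices}\label{sec:det}

By a \emph{lattice} we mean a $\ZZ_p[F]$-module isomorphic to $W^r$ for some $r$. Let $\Lambda=\ZZ_p[[F-1]]$. By the normal basis theorem, $\Hom(W,\ZZ_p)$ is free of rank one over $\Lambda$, and $W$ is its continuous dual. Duality therefore identifies lattices with finite free $\Lambda$-modules, contravariantly. In particular an extension of lattices is a lattice. A map between lattices of the same rank has a determinant in $\Lambda$, defined up to a unit, and an element of $\End(V)[1/p]$ has a well-defined determinant in $\Lambda[1/p]$.

We say that $\delta\in\Lambda$ has \emph{order} $e$ if its reduction in $\FF_p[[F-1]]$ is $(F-1)^e$ times a unit. If the determinant of $\phi\colon V\to V'$ has order $e$, then the dual of $\phi$ is injective mod $p$, with cokernel of dimension $e$. Hence $\phi$ is surjective and $\ker\phi\cong\ZZ_p^e$.

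\begin{lem}\label{lem:det}
Let $T$ be a $p$-complete spectrum with an action of $F$, and fix an $F$-equivariant isomorphism of graded groups $\pi_*T\cong R_*$. Let $\phi\colon\MU_*T\to\MU_*R$ be an $F$-equivariant $\MU_*$-linear map, defined in degrees $\le2m_0$. Rationalize and reduce modulo $\MU_{>0}$ to get endomorphisms $\bar\phi_m$ of $R_{2m}\otimes\QQ$. Suppose that $\det\bar\phi_m$ lies in $\Lambda$ and has order $e_m$, for all $m\le m_0$.

Then $\phi$ is surjective in each degree $2m\le2m_0$, and its kernel there is a free $\ZZ_p$-module of rank $\sum_ie_{m-i}\rk\MU_{2i}$.
\end{lem}

\begin{proof}
Both $\MU_{2m}T$ and $\MU_{2m}R$ rationalize to $\bigoplus_i\MU_{2i}\otimes R_{2m-2i}\otimes\QQ$. Filter them by the skeleta of $\MU$. As everything is in even degrees, the graded pieces are $H_{2i}(\MU)\otimes R_{2m-2i}$ in both cases. So the two groups are lattices, and they have bases related by a unipotent matrix over $\Lambda[1/p]$. Up to a unit, the determinant of $\phi$ is thus the determinant of the endomorphism $\phi\otimes\QQ$. By $\MU_*$-linearity this endomorphism is block triangular with respect to the direct sum above, with diagonal blocks $1\otimes\bar\phi_{m-i}$.
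\end{proof}

\subsection{Rezk's logarithm at large height}\label{sec:log}

For a connective spectrum $Y$, let $R[Y]_j$ be the $j$-th partial totalization of the Amitsur complex of the augmentation $R[Y]\to R$. This is an $\Einf$-ring. As a module it is the quotient of $R[Y]$ by the $(j+1)$-st tensor power of the augmentation ideal. For $Y=\ZZ$ we obtain rings $A_j$ with
\[
 \pi_*A_j=R_*[t]/(t-1)^{j+1},\qquad A_0=R .
\]
Put $z=\log t$. We identify $\pi_*gl_1A_j\otimes\QQ$ with $\pi_*A_j\otimes\QQ=\bigoplus_{k=0}^j(R_*\otimes\QQ)z^k$ by the logarithm. Define $\gamma_m\in\MU_{2m}\otimes\QQ$ by
\[
 \log\frac{\exp_{\MU}(s)}{s}=\sum_{m\ge1}\gamma_m\frac{s^m}{m!},
\]
where $\exp_{\MU}$ is the exponential of the universal formal group law. The $\gamma_m$ are polynomial generators of $\MU_*\otimes\QQ$.

Rezk's logarithm $\ell_N\colon gl_1A\to L_{K(N)}A$ is a natural $K(N)$-equivalence. We use the following formula for it \cite[Theorem~1.11]{Rezk}. Let $E$ be a Morava $E$-theory of height $N$, and let $A$ be a $K(N)$-local $\Einf$-$E$-algebra with even, torsion-free homotopy. Then, on the $A$-cohomology of a sphere,
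\begin{equation}\label{eq:rezk}
 \ell_N(u)=\sum_{r=0}^N(-1)^rp^{r(r-3)/2}\sum_{|H|=p^r}\psi_H(\log u)
\end{equation}
whenever $\log u$ is defined. Here $H$ runs through the subgroups of the $p$-torsion $(\ZZ/p)^N$ of the formal group. The $\psi_H$ are Ando's power operations \cite{Ando}; they are ring homomorphisms, defined after adjoining the torsion points. The formula is stated in \cite{Rezk} for $A=E$. The proof there shows that $\ell_N$ is the operation attached to a universal class in the $K(N)$-local homotopy of $\Sigma^\infty_+\Omega^\infty\Sph$, and computes that class in $E$-homology. It therefore applies to $E$-algebras.

\begin{prop}\label{prop:log}
Fix $m_0\ge0$ and put $N=m_0+3$. Then $\ell_N$ induces $F$-equivariant $\MU_*$-linear maps
\[
 \hat\ell\colon\MU_*(gl_1A_j)\longrightarrow\MU_*(A_j)
\]
in degrees $\le2m_0$, compatible as $j$ varies. Rationally and modulo $\MU_{>0}$, they have the form $az^k\mapsto\tau_k(a)z^k$, where $\tau_k$ acts on $R_{2m}\otimes\QQ$ by a matrix over $\QQ_p[F]$. Moreover:
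\begin{enumerate}
\item For $m=0$ we have $\tau_k=\prod_{i=0}^{N-1}(1-p^{i+k-1}F)$.
\item For $1\le m\le m_0$ the determinant of $\tau_k$ lies in $\ZZ_p[F]$. Modulo $p$ it is $1$ if $k\ge1$, and $1-F$ if $k=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Choose polynomial generators $a_i$ of $\pi_*\MU_{(p)}$ such that $a_{p^n-1}$ is the Hazewinkel generator $v_n$ and the others map to zero in $BP_*$. Then $\MU_*R=W[a_i,b_i]$, where
\[
 x=y+b_1y^2+b_2y^3+\cdots
\]
expresses the orientation $x$ of $R$ in terms of the orientation $y$ of $\MU$. We give $a_i$ and $b_i$ weight $i$.

The logarithm extends to an $\MU$-linear map $\MU\otimes gl_1A_j\to L_{K(N)}(\MU\otimes A_j)$. The homotopy of the target arises from $\MU_*A_j$ by inverting $v_N$ and completing at $(p,v_1,\dots,v_{N-1})$. Set to zero all $a_i$ and $b_i$ with $i>m_0$, except for $v_N$. Also set to zero all monomials of weight $>m_0$ in the $a_i$ and $b_i$ with $i\le m_0$. This is compatible with the completion, because $v_1,\dots,v_{N-1}$ become nilpotent. Since $v_N$ has weight $p^N-1>m_0$, the resulting ring agrees with $\MU_*A_j$ in degrees $0,\dots,2m_0$. This defines $\hat\ell$.

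\emph{The power operations.} To compute modulo $\MU_{>0}$, set the $a_i$ with $i\le m_0$ to zero and set $v_N=1$. The formal group law in $y$ becomes Honda's law over $\ZZ_p$, with logarithm $\lambda(y)=\sum_ip^{-i}y^{p^{Ni}}$. This specialization factors through $L_{K(N)}(E\otimes A_j)$, where $E$ belongs to the Honda group over $\FF_p$. So we may use \eqref{eq:rezk}, with $H$ a group of $p$-torsion points of Honda's law over $\overline\ZZ_p$. Write
\[
 \log(x/y)=\sum_{n=1}^{m_0}\beta_ny^n ,
\]
so that $\beta_n$ has weight $n$. As $\lambda(y)\equiv y\bmod y^{p^N}$, the class $\gamma_n$ specializes to $n!\,\beta_n$ for $n\le m_0$. Thus $R_{2m}\otimes\QQ$ is identified with the polynomials of weight $m$ in the $\beta_n$, with coefficients in $W[1/p]$.

Let $|H|=p^r$. Then $\psi_H$ acts on $W$ by $F^r$, since it is a ring map which lifts the $p^r$-th power map. It sends $t$ to $t^{p^r}$, since $t$ comes from $\Sph[\ZZ]$. Hence $\psi_H(z^k)=p^{rk}z^k$, and $\hat\ell$ has the asserted form.

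On classes from $\MU$ we use Quillen's formula \cite{Quillen,Ando}. Divided by the appropriate power of $\prod_{h\ne0}x(h)$, the total power operation is a stable multiplicative operation. It sends the Euler class $x$ to $x\prod_{h\in H\smallsetminus0}x(\,\cdot+h)/x(h)$, where $x(\,\cdot+h)$ is the translate of $x$ by $h$. On coefficients it therefore sends $\exp_{\MU}(s)$ to this product, expanded in the logarithmic coordinate $s=\lambda(y)$. Take logarithms and compare coefficients of $s^i$. With $\partial=d/ds=\lambda'(y)^{-1}d/dy$, this gives
\[
 \psi_H(\gamma_i/i!)=\mathrm{const}+\sum_nc_{in}\beta_n,\qquad c_{in}=\frac1{i!}\sum_{h\in H}(\partial^iy^n)(h).
\]
We have $\lambda'(y)\equiv1\bmod p^{N-1}$ and $N-1-v_p(m_0!)\ge2$. So for $i\le m_0$ the $c_{in}$ are integral, and
\[
 c_{in}\equiv0\quad(n<i),\qquad c_{ii}\equiv p^r\pmod{p^2}.
\]

\emph{The determinant.} Filter the polynomials of weight $m$ by their degree $d$ in the $\beta_n$. The substitution $\psi_H$ is affine linear, so its weight $m$ component preserves this filtration. Modulo $p^2$, its linear part never lowers weights. Hence on the graded piece of degree $d$ the weight $m$ component is congruent to $p^{rd}$ times the identity modulo $p^2$.

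The coefficients in \eqref{eq:rezk} have valuation at least $-1$, and the number of subgroups of order $p^r$ is the Gaussian binomial coefficient $\binom Nr_p$. Thus $\tau_k$ is block triangular, and for $d\ge1$ its diagonal block of degree $d$ is congruent mod $p$ to the scalar
\[
 \sum_r(-1)^rp^{r(r-1)/2}\binom Nr_p(p^{d+k-1}F)^r=\prod_{i=0}^{N-1}(1-p^{i+d+k-1}F).
\]
For $m=0$ we have $d=0$, and the same formula holds exactly. This is (a). For $m\ge1$ we have $d\ge1$, and exactly one monomial, namely $\beta_m$, has $d=1$. This gives (b).
\end{proof}

\subsection{Construction of an exponential}\label{sec:exp}

We use the Taylor towers $P_k$ of \cite{Goodwillie}, in the generality of \cite[Section~6.1]{LurieHA}. Recall that the $k$-th layer of $I$ is $(Y^{\otimes k})_{h\Sigma_k}$, and that $I(Y)\to P_kI(Y)$ is $k$-connected for connected $Y$ \cite{AK}.

\begin{lem}\label{lem:layers}
On connected spectra, the $k$-th layer of $U_R$ is $R\otimes(Y^{\otimes k})_{h\Sigma_k}$, and $U_R(Y)\to P_kU_R(Y)$ is $k$-connected.
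\end{lem}

\begin{proof}
The rule $1+a\mapsto a$ is a natural equivalence of pointed spaces $\Omega^\infty U_R(Y)\simeq\Omega^\infty(R\otimes I(Y))$. The functor $\Omega^\infty$ commutes with $P_k$, and homogeneous functors deloop uniquely. So the layers of $U_R$ and $R\otimes I$ agree. In particular they are connected, and the connectivity statement can be checked after applying $\Omega^\infty$.
\end{proof}

For a connective $\ZZ$-module $Y$, let $\widehat U(Y)$ be the fiber of $gl_1(\lim_jR[Y]_j)\to gl_1R$. If $Y$ is connected, so is the augmentation ideal, and $\widehat U(Y)=U_R(Y)$. For $\xi\in\MU_{2m}\widehat U(\ZZ)$ write
\[
 \log\xi=\sum_{k\ge1}\tilde\xi_k\frac{z^k}{k!},\qquad\tilde\xi_k\in\MU_{2m}R\otimes\QQ .
\]
Let $\xi_k\in R_{2m}\otimes\QQ=H_{2m}(R)\otimes\QQ$ be the reduction of $\tilde\xi_k$ modulo $\MU_{>0}$.

\begin{lem}\label{lem:exp}
Fix $m\ge0$, and apply Proposition~\ref{prop:log} with $m_0=m$. For every $e\in H_{2m}(R)$ there is a class $\xi\in\MU_{2m}\widehat U(\ZZ)$ with $\tau_k(\xi_k)=e$ for all $k\ge1$.
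\end{lem}

\begin{proof}
For $k\ge1$, the fiber $T_k$ of $gl_1A_k\to gl_1A_{k-1}$ has homotopy $R_*\cdot(t-1)^k$. The map $\hat\ell$ restricts to $\MU_*T_k\to\MU_*R\cdot(t-1)^k$, and the endomorphisms $\bar\phi$ of Lemma~\ref{lem:det} are the $\tau_k$. By that lemma and Proposition~\ref{prop:log}, this restriction is surjective for $k=1$ and bijective for $k\ge2$. All groups involved are in even degrees, so we can pass to the limit and obtain a surjection
\[
 \hat\ell\colon\MU_{2m}\widehat U(\ZZ)\longrightarrow(t-1)\,\MU_{2m}(R)[[t-1]].
\]
Lift $e$ to $\tilde e\in\MU_{2m}R$, and choose $\xi$ with $\hat\ell(\xi)=\tilde e\cdot(t-1)$. The claim follows from $t-1=\sum_{k\ge1}z^k/k!$.
\end{proof}

\begin{thm}\label{thm:exp}
There is a sum $P$ of even non-negative shifts of $\MU$, and an $\MU$-linear natural transformation of functors on connected $\ZZ$-modules
\[
 \Xi\colon(\MU\otimes Y)\oplus(P\otimes I(Y))\longrightarrow\MU\otimes U_R(Y),
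\]
which is the canonical map on the first summand and is a $p$-adic equivalence.
\end{thm}

\begin{proof}
On connective $\ZZ$-modules we have $\Omega^\infty Y=\Map_\ZZ(\ZZ,Y)$ and $\widehat U(0)=0$. By the Yoneda lemma, each $\xi\in\MU_{2m}\widehat U(\ZZ)$ defines a natural transformation
\[
 \Xi_\xi\colon\Sigma^{2m}I\to\MU\otimes\widehat U .
\]
We first compute its effect on the layers of the Taylor tower.

On the multilinear functors belonging to the $k$-th layers, $\Xi_\xi$ induces by Lemma~\ref{lem:layers} a natural map
\[
 \Sigma^{2m}Y_1\otimes\dots\otimes Y_k\longrightarrow\MU\otimes R\otimes Y_1\otimes\dots\otimes Y_k ,
\]
where all tensor products are over $\Sph$. Such a map is determined by a map of $\ZZ^{\otimes k}$-modules, that is, by a class $c_k(\xi)\in\pi_{2m}(\MU\otimes R\otimes\ZZ^{\otimes k})$. We claim that the rationalization of $c_k(\xi)$ is $\tilde\xi_k$.

The rule $y\mapsto\exp(y)$ maps the group ring of $Y$, and its completion, to the truncated symmetric algebras on $Y_\QQ$. This gives natural maps
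\[
 \epsilon_k\colon I(Y)\to\Sym^k(Y_\QQ),\qquad\log_k\colon\widehat U(Y)\to R\otimes\Sym^k(Y_\QQ),
\]
where the second also uses the logarithm of a nilpotent rational ring. The map $\epsilon_k$ induces a rational equivalence on $k$-th layers. Under the Yoneda lemma it corresponds to $z^k/k!$, the term of degree $k$ in $t-1$. The composite $\log_k\circ\,\Xi_\xi$ corresponds to $\tilde\xi_kz^k/k!$, so it equals $\tilde\xi_k\otimes\epsilon_k$. Finally, $\log(1+a)$ and $a$ agree on higher homotopy groups. So $\log_k$ and $R\otimes\epsilon_k$ induce the same map on the homotopy groups of the $k$-th multilinear functors. This proves the claim.

In particular, the image of $c_k(\xi)$ under base change along $\MU\otimes\ZZ^{\otimes k}\to\ZZ$ is $\xi_k$. Hence $\xi_k$ is \emph{integral}: it lies in the torsion-free group $H_{2m}(R)$.

Call a subset of $H_{2m}(R)$ a basis if it reduces to an $\FF_p$-basis mod $p$. For each $m$ choose a basis, and for each of its elements $e$ choose a class $\xi(e)$ as in Lemma~\ref{lem:exp}. Let $P$ have one summand $\Sigma^{2m}\MU$ for each such $e$, and define $\Xi$ on $P\otimes I$ by the maps $\Xi_{\xi(e)}$.

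Suppose that $(k,m)\ne(1,0)$. By Proposition~\ref{prop:log}, $\det\tau_k$ is a unit of $\Lambda$. By integrality, $\tau_k^{-1}$ sends our basis into $H_{2m}(R)$, so it preserves this lattice. Having unit determinant, it is an automorphism of the lattice. Thus the classes $\xi(e)_k=\tau_k^{-1}(e)$ form a basis of $H_{2m}(R)$.

If $(k,m)=(1,0)$, then $\tau_1$ is a unit times $1-F$. It is a surjection $W\to W$ with kernel $\ZZ_p$. So the classes $\xi(e)_1$ together with $1$ form a basis of $H_0(R)=W$. The class $1$ is the contribution of the summand $\MU\otimes Y$.

For each $k$, the map induced by $\Xi$ on multilinear functors is given by a map of connective $\MU\otimes\ZZ^{\otimes k}$-modules. We have shown that it becomes an equivalence after base change to $\FF_p$. So it is a $p$-adic equivalence. Therefore $\Xi$ is a $p$-adic equivalence on all layers, and the theorem follows from the convergence of the towers.
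\end{proof}

\subsection{Arbitrary group rings}\label{sec:general}

\begin{thm}\label{thm:Q}
For every connected $p$-complete spectrum $Y$ of finite type, $Q_R(Y)$ is $H$-null.
\end{thm}

\begin{proof}
If $Y$ is a $\ZZ$-module, Theorem~\ref{thm:exp} gives $\MU\otimes Q_R(Y)\simeq(P\otimes I(Y))^\wedge_p$, and Lemma~\ref{lem:null}(b) applies.

In general, consider the cosimplicial spectrum $Y^s=\ZZ^{\otimes(s+1)}\otimes Y$. Each term is a connected $p$-complete $\ZZ$-module of finite type, and $Y=\Tot Y^\bullet$. It suffices to prove that $U_R(Y)\to\Tot U_R(Y^\bullet)$ is an equivalence. By Lemma~\ref{lem:layers} we may replace $U_R$ by one of its layers.

Now $(Y^\bullet)^{\otimes k}$ is the Amitsur complex of the ring $\ZZ^{\otimes k}$, tensored with $Y^{\otimes k}$. The unit $\Sph\to\ZZ^{\otimes k}$ has connected fiber. So the fiber of $Y^{\otimes k}\to\Tot_s(Y^\bullet)^{\otimes k}$ is $s$-connected. The functor $R\otimes(-)_{h\Sigma_k}$ preserves connectivity and commutes with the finite limit $\Tot_s$. Letting $s$ tend to infinity gives the result.
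\end{proof}

\section{Topological applications}

From now on, group rings and Thom spectra over $\Sph_W$, and their tensor products, are $p$-completed.

\subsection{$\Einf$-maps between Thom spectra}\label{sec:thom}

Put $B=bsl_1\Sph_W$. A map $g\colon Y\to B$ from a connected spectrum has a Thom spectrum $Mg\in\CAlg(\Sph_W)$. For a $p$-complete $\Sph_W$-algebra $A$, the space of algebra maps $Mg\to A$ is the space of null-homotopies of $Y\to bsl_1A$ \cite{ABGHR}. Let $\Gamma(g)$ be the fiber of $g$. The null-homotopy belonging to the identity of $Mg$ gives a map
\[
 \kappa\colon\Gamma(g)\longrightarrow sl_1Mg .
\]
We call $g$ \emph{$\MU$-orientable} if the composite $Y\to bsl_1R$ is null.

A map $g_0\colon Y_0\to bsl_1\Sph$ from a connected spectrum with finitely generated homotopy groups induces a map $g\colon(Y_0)^\wedge_p\to B$, and $Mg=Mg_0\otimes\Sph_W$.

\begin{exmpl}\label{ex:orientable}
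Every map which factors through the complex $J$-homomorphism $j\colon bu^\wedge_p\to B$ is $\MU$-orientable. This covers the trivial map, and the maps defining $\mathrm{MSU}$, $\mathrm{MSp}$ and $\MU\langle2n\rangle$. For odd $p$, the real $J$-homomorphism on $bo\langle4n\rangle$ is the composite of $j$ with one half of the complexification map. So $\mathrm{MSO}$, $\MSpin$, $\MString$ and all $\mathrm{MO}\langle4n\rangle$ are covered at odd primes.
\end{exmpl}

\begin{thm}\label{thm:main}
Let $Y$ be connected and $p$-complete of finite type, and let $g\colon Y\to B$ be $\MU$-orientable.
\begin{enumerate}
\item The cofiber of $\kappa\colon\Gamma(g)\to sl_1Mg$ is $H$-null.
\item For every connected fp-spectrum $X$ and every $f\colon X\to B$, the Thom spectrum functor induces an equivalence
\[
 \Map_{/B}(X,Y)\xrightarrow{\ \simeq\ }\Map_{\CAlg(\Sph_W)}(Mf,Mg).
\]
\end{enumerate}
In particular, this functor is fully faithful on $\MU$-orientable maps out of connected $p$-complete fp-spectra of finite type.
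\end{thm}

\begin{proof}
(a) For a connective $p$-complete $\Sph_W$-algebra $A$, let $D_A$ be the cofiber of the natural map
\[
 \mathrm{fib}(Y\to bsl_1A)\longrightarrow sl_1(A\otimes_{\Sph_W}Mg).
\]
We must show that $D_{\Sph_W}$ is $H$-null. Put $R^s=\MU^{\otimes(s+1)}\otimes\Sph_W$.

Let $C$ be $\Sph_W$ or $Mg$. We claim that $sl_1C=\Tot sl_1(\MU^{\otimes(\bullet+1)}\otimes C)$. The $s$-th normalized term of this cosimplicial spectrum has the homotopy groups of the corresponding term for $\tau_{\ge1}(\MU^{\otimes(\bullet+1)}\otimes C)$. It is thus connected and $2s$-connective, and the totalization is connected. So the claim can be checked after applying $\Omega^\infty$, where it follows from the convergence of the $\MU$-Adams tower of $C$. Consequently
\[
 D_{\Sph_W}=\Tot D_{R^\bullet}.
\]

The composite $Y\to bsl_1R^s$ is null. A null-homotopy identifies $R^s\otimes_{\Sph_W}Mg$ with $R^s[Y]$, and the map defining $D_{R^s}$ with the canonical map $sl_1R^s\oplus Y\to sl_1R^s[Y]$. So $D_{R^s}\simeq Q_{R^s}(Y)$. By the Thom isomorphism $R^s\simeq R[Y']$, with $Y'=(bu^\wedge_p)^{\oplus s}$. Hence $Q_{R^s}(Y)$ is the fiber of $Q_R(Y'\oplus Y)\to Q_R(Y')$, which is $H$-null by Theorem~\ref{thm:Q}. Part (a) follows.

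(b) The source is the space of null-homotopies of $X\to B\to\Sigma\Gamma(g)$. The target is the space of null-homotopies of the further composite with $\Sigma\kappa$, and the Thom spectrum functor is given by composition with $\Sigma\kappa$. By (a) and Lemma~\ref{lem:null}(a), $\kappa$ induces an equivalence on $\map(X,-)$.
\end{proof}

\begin{rem}\label{rem:frob}
If $f$ and $g$ come from maps $f_0$ and $g_0$ to $bsl_1\Sph$ as above, then $(Mg_0)^\wedge_p$ is the spectrum of homotopy fixed points of $F$ on $Mg$. Hence
\[
 \Map_{\Einf}\bigl(Mf_0,(Mg_0)^\wedge_p\bigr)\simeq\Map_{/B}(X,Y)^{h\ZZ},
\]
where $\ZZ$ acts through $F$ on $B$. Some hypothesis on $X$ is needed: if $X$ is a sphere and $f$ is trivial, then $Mf$ is a free algebra.
\end{rem}

\begin{cor}\label{cor:grouprings}
Let $X$ be a connective fp-spectrum, and let $Y$ be connected and $p$-complete of finite type. The space of augmented $\Sph_W$-algebra maps $\Sph_W[X]\to\Sph_W[Y]$ is $\Map(X,Y)$. The space of augmented $\Einf$-maps $\Sph[X]^\wedge_p\to\Sph[Y]^\wedge_p$ is the free loop space of $\Map(X,Y)$.
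\end{cor}

\begin{proof}
The first space is $\Map(X,U_{\Sph_W}(Y))$. Theorem~\ref{thm:main}(a) with $g=0$ says that $Q_{\Sph_W}(Y)$ is $H$-null, so Lemma~\ref{lem:null}(a) gives the first claim. The map $Y\to U_{\Sph_W}(Y)$ is equivariant for the trivial action of $F$ on $Y$. Taking homotopy fixed points gives the second claim.
\end{proof}

\subsection{The units of $\MU$ at odd primes}\label{sec:unitsMU}

To make Theorem~\ref{thm:main} explicit we need to know the units of one Thom spectrum. In this subsection and the next, $p$ is odd and $c$ is a primitive root mod $p^2$. Let $G$ be the $p$-completion of $gl_1R$, so that $\pi_0G=1+pW$.

Let $\Gamma_0$ be the fiber of the $J$-homomorphism $bu^\wedge_p\to(bgl_1\Sph^\wedge_p)^\wedge_p$. As above there is a map $\kappa\colon\Gamma_0\to G$. For $m\ge1$ it sends the rational class lying over the Bott generator of $\pi_{2m}bu$ to $\pm\gamma_m$; this is the usual description of the Hirzebruch series \cite[Section~3]{AHR}.

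The Adams conjecture lifts $\psi^c-1$ to a map of spaces $BU\to\Omega^\infty\Gamma_0$. In particular $(c^m-1)\gamma_m\in R_{2m}$. At odd primes this map is the inclusion of the first factor in the splitting $G/U\simeq BU\times\mathrm{Cok}\,J$. So the Bousfield--Kuhn functor turns it into an equivalence $\KU^\wedge_p\simeq L_{K(1)}\Gamma_0$, under which the projection to $L_{K(1)}bu$ is $\psi^c-1$; compare \cite[Section~7]{AHR}. Let $\iota\colon\Gamma_0\to ku^\wedge_p$ be the connective lift of the localization map.

\begin{thm}\label{thm:unitsMU}
There is a map $\epsilon\colon G\to ku^\wedge_p$ with $\epsilon\kappa\simeq\iota$ whose fiber is $H$-null.
\end{thm}

\begin{proof}
\emph{The $K(1)$-local logarithm.} Regard $a\in R_{2m}$ as an element of the $p$-completion of $\KU_0R=W[b_1,b_2,\dots]$. For $m\ge1$, formula \eqref{eq:rezk} reads $\ell_1(a)=a-p^{m-1}\psi(a)$, where $\psi(a)\equiv a^p\bmod p$. By the Hattori--Stong theorem, $R_{2m}/p\to\KU_0R/p$ is injective. Hence $\ell_1$ is injective on $\pi_{2m}G/p$ for $m\ge2$.

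The same holds for $m=1$. Indeed $R_2=W\gamma_1$, the image of $\gamma_1$ is $b_1$ plus a constant, and $a-a^p\ne0$ for a non-constant polynomial $a$ over $\FF$. It holds for $m=0$ because $(1-F/p)\log\colon1+pW\to W$ is bijective.

Put $L=\tau_{\ge0}L_{K(1)}R$. We have shown that the cofiber of $\ell_1\colon G\to L$ has even, torsion-free homotopy. Therefore
\begin{equation}\label{eq:sat}
 \MU_*G\to\MU_*L\quad\text{is injective with torsion-free cokernel.}
\end{equation}

\emph{Construction of $\epsilon$.} Let $\sigma\colon\KU^\wedge_p\to L_{K(1)}R$ be the localization of $\ell_1\kappa$. We claim that $\sigma$ is injective on $\KU_0(-)/p$. The source $\KU_0(\KU)/p$ is the ring of locally constant functions $\ZZ_p^*\to\FF_p$. A nonzero subrepresentation of it contains a nonzero vector which is fixed by $1+p\ZZ_p$ and is an eigenvector for $\FF_p^*$. So a nonzero kernel would contain the Hurewicz image of the generator of $\pi_{2m}\KU$ for some $m$ with $2\le m\le p$.

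That generator maps to $\pm\ell_1((c^m-1)\gamma_m)$. It therefore suffices to see that $(c^m-1)\gamma_m$ is not divisible by $p$ in $R_{2m}$. If $m\ne p-1$, then $c^m-1$ is a unit, and the coefficient of $b_1^m$ in the image of $\gamma_m$ in ordinary homology is the unit $\pm(m-1)!$. If $m=p-1$, the Todd genus of $(c^m-1)\gamma_m$ is $(c^m-1)B_m/m$, which is a unit by the von Staudt--Clausen theorem.

Dually, $\sigma$ is surjective on $p$-complete $K$-cohomology, so it has a retraction $\rho$. Passing to connective covers gives $\sigma\colon ku^\wedge_p\to L$ and $\rho\colon L\to ku^\wedge_p$. Put $\epsilon=\rho\ell_1$. Then $\epsilon\kappa\simeq\iota$.

\emph{The fiber.} The map $\iota$ is a rational equivalence. In positive degrees this is clear, and in degree zero it follows from $\ell_1(1+p)\ne0$. So every element of $\mathcal K=\sigma_*\MU_*(ku^\wedge_p)$ has a nonzero multiple which comes from $\MU_*\Gamma_0$. By \eqref{eq:sat}, $\mathcal K$ is contained in $\MU_*G$, and $\epsilon$ maps it isomorphically onto $\MU_*(ku^\wedge_p)$. If $C$ is the fiber of $\epsilon$, we get
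\[
 \MU_*G=\mathcal K\oplus\MU_*C .
\]

Fix $m_0$, and consider the map $\hat\ell\colon\MU_*G\to\MU_*R$ of Proposition~\ref{prop:log}. Identify $\pi_0G$ with $W$ by $p^{-1}\log$. In Lemma~\ref{lem:det} we then have $\bar\phi_0=p\tau_0$, and $\bar\phi_m=\tau_0$ for $m\ge1$. All their determinants have order one. So $\hat\ell$ is surjective, and its kernel in degree $2m$ is free of rank $\sum_{i\le m}\rk\MU_{2i}$. This is also the rank of $\mathcal K$ in that degree.

We claim that $\hat\ell$ kills $\mathcal K$. As the target is torsion-free, it suffices to check this on $\pi_*\Gamma_0\otimes\QQ$. In degree zero, $\tau_0$ contains the factor $1-F$, and $\pi_0\Gamma_0=1+p\ZZ_p$. In positive degrees, $\ell_N\kappa$ factors through $L_{K(N)}\Gamma_0\simeq L_{K(N)}\Sph$, whose homotopy in these degrees is torsion.

Since $\mathcal K$ is a direct summand of the right rank, it is the whole kernel. So $\MU_*C\cong\MU_*R$ as $\MU_*$-modules in degrees $\le2m_0$. As $m_0$ was arbitrary, $\MU\otimes C$ is the $p$-completion of a sum of even non-negative shifts of $\MU$. Lemma~\ref{lem:null}(b), with $T=S^0$, shows that $C$ is $H$-null.
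\end{proof}

\subsection{$\Einf$-endomorphisms of $\MSpin$ and $\MString$}\label{sec:string}

Fix $n\ge1$ and put $M=\mathrm{MO}\langle4n\rangle$, the Thom spectrum over $Y_0=bo\langle4n\rangle$. Thus $M=\MSpin$ for $n=1$, and $M=\MString$ for $n=2$.

For even $m\ge2n$, the construction of $\kappa$ sends a generator of $\pi_{2m}Y_0$ to a class $\kappa_m\in\pi_{2m}M\otimes\QQ$. These classes are polynomial generators of $\pi_*M\otimes\QQ$. Up to universal nonzero factors, the characteristic series of an orientation in \cite{AHR,NS} is the sequence of its values on the $\kappa_m$.

\begin{defin}
Let $\mathrm{Mom}^{(1)}_{\ge2n}\half$ be the set of sequences $(\lambda_m)$ in $\ZZ\half$, indexed by the even integers $m\ge2n$, with the following property. For every odd prime $p$ there is a $\ZZ_p$-valued measure $\mu_p$ on $\ZZ_p^*/\{\pm1\}$ such that
\[
 \int1\,d\mu_p=1\qquad\text{and}\qquad\int u^m\,d\mu_p(u)=\lambda_m\quad\text{for all }m .
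\]
Convolution of measures makes this a monoid under termwise multiplication.
\end{defin}

This monoid is uncountable, since it contains $(1+q_m)$ for every sequence $(q_m)$ in the group $\mathrm{Mom}^{(0)}_{\ge2n}$ of \cite[Theorem~2.4.9]{NS}.

\begin{thm}\label{thm:string}
Every $\Einf$-endomorphism of $M\half$ multiplies each $\kappa_m$ by a scalar $\lambda_m$. This defines an isomorphism of monoids
\[
 \pi_0\End_{\Einf}(M\half)\xrightarrow{\ \cong\ }\mathrm{Mom}^{(1)}_{\ge2n}\half .
\]
\end{thm}

\begin{proof}
\emph{One prime at a time.} Let $p$ be odd, let $Y=(Y_0)^\wedge_p$, and let $g\colon Y\to B$ be the $J$-homomorphism. The spectrum $Y$ is an fp-spectrum. By Theorem~\ref{thm:main}, the space of $\Einf$-maps $M\to M\otimes\Sph_W$ is $\Map_{/B}(Y,Y)$. Using the identity as base point, we identify it with $\Omega^\infty\map(Y,\Gamma(g))$. By Example~\ref{ex:orientable},
\[
 \Gamma(g)=\Gamma(j)\times_{bu^\wedge_p}Y .
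\]

We compute $\pi_i\map(Y,-)$ on the three terms of this pullback, for $i\ge0$. Since $Y$ is $4n$-connective, we may replace connective covers by periodic spectra. For $Y$ we get $\pi_i\map(Y,\KO^\wedge_p)$, and for $bu^\wedge_p$ we get $\pi_i\map(Y,\KU^\wedge_p)$. For $\Gamma(j)$, Theorems~\ref{thm:main}(a) and~\ref{thm:unitsMU} show that $\epsilon\kappa$ also induces an isomorphism onto $\pi_i\map(Y,\KU^\wedge_p)$.

These groups vanish for odd $i$, and their elements are determined by their effect on rational homotopy \cite[Section~9]{AHR}. Since $\epsilon\kappa\simeq\iota$ on $\Gamma_0$, it follows that $\Gamma(j)\to bu^\wedge_p$ induces $\psi^c-1$. Now $\KU^\wedge_p=\KO^\wedge_p\oplus\Sigma^2\KO^\wedge_p$, and $\psi^c-1$ is invertible on the second summand. The Mayer--Vietoris sequence therefore shows that $\pi_1\map(Y,\Gamma(g))=0$, and that $\pi_0\map(Y,\Gamma(g))$ maps isomorphically onto
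\[
 (\psi^c-1)\,[Y,\KO^\wedge_p]\subset[Y,\KO^\wedge_p]=[Y,Y].
\]

The group $[Y,Y]$ is the group of measures on $\ZZ_p^*/\{\pm1\}$, where a measure acts on $\pi_{2m}$ by its $m$-th moment \cite[Section~9]{AHR}. The map $\psi^c-1$ is injective on it, and its image consists of the measures of total mass zero \cite[Proposition~2.3.10]{NS}. Adding the identity, we see that $\pi_0\Map_{/B}(Y,Y)$ is the set of measures of total mass one. By naturality of $\kappa$, the Thom map of such a measure multiplies $\kappa_m$ by the $m$-th moment.

Frobenius acts trivially on this set, because the set injects into $[Y,Y]$. As $\pi_1$ vanishes, Remark~\ref{rem:frob} gives the same description of $\pi_0\Map_{\Einf}(M,M^\wedge_p)$.

\emph{All odd primes together.} With the identity as base point, $\pi_0\End_{\Einf}(M\half)=[Y_0,S]$, where $S=sl_1(M\half)$. The cofiber of $S\to\prod_{p\ne2}S^\wedge_p$ is a rational spectrum with homotopy $\pi_*S\otimes V$, where $V=(\prod_{p\ne2}\ZZ_p)/\ZZ\half$. This homotopy lies in degrees divisible by $4$. So there is an exact sequence
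\[
 0\to[Y_0,S]\to\prod_{p\ne2}[Y_0,S^\wedge_p]\to\prod_m\pi_{2m}S\otimes V .
\]
The last map sends a family of measures $(\mu_p)$ to the sequence whose $m$-th term is $\kappa_m$ tensored with the class of $(\int u^md\mu_p-1)_p$ in $V$. Its kernel consists of the families whose $m$-th moments are all equal to one element of $\ZZ\half$, for each $m$. A measure is determined by these moments, so we obtain the asserted bijection. Composition of endomorphisms multiplies the scalars $\lambda_m$.
\end{proof}

Let $w\colon\MString\to\tmf$ be an $\Einf$-refinement of the Witten genus \cite{AHR}.

\begin{cor}\label{cor:tmf}
For every $\Einf$-map $w'\colon\MString\to\tmf$ there is a unique class $\phi\in\pi_0\End_{\Einf}(\MString\half)$ such that $w'$ and $w\half\circ\phi$ have the same characteristic series.
\end{cor}

\begin{proof}
By \cite[Theorem~3.2.6]{NS}, the characteristic series of $w'$ is $((1+q_m)G_m)$ for some $(q_m)\in\mathrm{Mom}^{(0)}_{\ge4}$, while that of $w$ is $(G_m)$. Since $G_m\ne0$ for even $m\ge4$, the required $\phi$ is the unique class with $\lambda_m=1+q_m$.
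\end{proof}

\begin{rem}
By \cite[Theorem~3.3.2]{NS}, an $\Einf$-String orientation of $\KO$ lifts to $\tmf$ exactly when its measures lie in the zeta-ideals. Evaluating Corollary~\ref{cor:tmf} at the cusp interprets this condition without modular forms. After inverting $2$, such an orientation has the characteristic series of the $\hat A$-genus composed with an $\Einf$-endomorphism of $\MString$.
\end{rem}

\end{document}
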